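\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=2.6cm,right=2.6cm,top=3cm,bottom=3.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\V}{\mathrm V}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Riesz}{\mathrm{Riesz}}
\newcommand{\Sine}{\mathrm{Sine}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1.}\ }

\begin{document}
\title[A Lee--Yang theorem for convex repulsions]{A Lee--Yang theorem for the Riesz gas\\ and for all convex repulsions in dimension one}
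\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider particles on a line or a circle with a convex repulsive pair potential, such as the Riesz gas and the $\beta$-ensembles. We prove that, at every temperature and in every external field, the generating function of the number of particles in an interval has only real zeros. Among nonincreasing potentials, this property characterizes convexity. When the potential is integrable at infinity, we deduce that the Gibbs state is unique and that the pressure is analytic. In particular, the Riesz gas has no phase transition for any $s>1$, whereas the classical theory requires $s>2$. For the long-range Riesz gas and for the $\Sine_\beta$ process, we obtain a local central limit theorem for every $\beta>0$. The proof rests on a Lee--Yang theorem for integer-valued Gaussian fields on arbitrary graphs. It combines an induction on the edges with Bochner's tube theorem and the Gauss--Lucas theorem.
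\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Gases with convex repulsion}
This paper locates the complex zeros of the partition function for a class of one-dimensional particle systems that contains the Riesz gas and the log-gas.

A \emph{convex repulsion} on the line is a convex nonincreasing function $g:(0,\infty)\to\R\cup\{+\infty\}$. On the circle $\T=\R/\Z$, which we identify with $[0,1)$, it is a convex function $g:(0,1)\to\R$ such that $g(1-r)=g(r)$. Let $\beta>0$, and let $\lambda$ be a $\sigma$-finite Borel measure on the line or on the circle. The partition function of $N$ particles is
\begin{equation}\label{eq:ZN}
 Z_N=\int_{x_1<\cdots<x_N}\exp\Bigl(-\beta\sum_{i<j}g(x_j-x_i)\Bigr)\dd\lambda(x_1)\cdots\dd\lambda(x_N),\qquad Z_0=1 .
\end{equation}
If $0<Z_N<\infty$, then the normalized integrand is the law of the \emph{canonical gas}. On the line, if $g\geq0$ and $\lambda$ is finite, then the \emph{grand-canonical gas} is obtained by drawing $N$ with probability proportional to $Z_N$. We call each of these point processes a \emph{convex gas}. The measure $\lambda$ is arbitrary, so it may encode an external potential, a boundary condition or a lattice. The main examples are the following.
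\begin{itemize}
\item \emph{The circular Riesz gas} of Boursier~\cite{B1,B2}, for $s\in(0,1)\cup(1,\infty)$. Here $\dd\lambda=N\dd x$ and $g=2N^{-s}g_s$, where $g_s(r)=\zeta(s,r)+\zeta(s,1-r)$ and $\zeta$ is the Hurwitz zeta function. This kernel is convex, since $g_s''(r)=s(s+1)\sum_{k\in\Z}|r+k|^{-s-2}$.
\item \emph{The $\beta$-ensembles}, with $g(r)=-\log r$ on the line or $g(r)=-\log\sin(\pi r)$ on the circle, and the Riesz gases on the line, with $g(r)=r^{-s}/s$ for $s\geq-1$ and $s\neq0$. The confining potential is arbitrary.
\item \emph{The long-range antiferromagnetic Ising chain}, for which $g(r)=r^{-s}$ and $\lambda$ is carried by $\Z$.
\end{itemize}

\subsection{Phase transitions and the Lee--Yang method}
Yang and Lee~\cite{LY} showed that the pressure can be singular at an activity $z>0$ only if zeros of the grand partition function $\Xi(z)=\sum_NZ_Nz^N$ approach $z$ as the volume grows. The most favorable case is the one in which all the zeros are real, hence negative. There is then no singularity at positive activity, and the number of particles is distributed as a sum of independent Bernoulli variables, or as a limit of such sums. This happens for free fermions and for monomer--dimer systems, but it is exceptional for interacting particles.

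In dimension one, phase transitions are usually excluded by a different argument, which requires the interaction between two half-lines to be finite. For a potential that decays like $r^{-s}$, this means that $s>2$. This condition cannot be dropped in general, because attractive potentials produce phase transitions for $1<s\leq2$. Any proof that a repulsive system has no transition in this range must therefore use the sign of the interaction.

\subsection{The gas in height coordinates}
The analysis of the Riesz gas in~\cite{B1,B2} relies on the convexity of the energy as a function of the gaps. We use convexity in the inverse coordinates. Let $h(a)$ be the number of particles to the left of $a$. If $g$ is smooth and tends to zero at infinity, then $g(r)=\int_0^\infty(\ell-r)_+g''(\ell)\dd\ell$, and therefore
\begin{equation}\label{eq:heights}
 \sum_{i<j}g(x_j-x_i)=\iint_{a<b}\binom{h(b)-h(a)}{2}\,g''(b-a)\,\dd a\,\dd b .
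\end{equation}
Thus $h$ is an integer-valued field whose energy is a Dirichlet form, up to linear terms. The convexity of $g$ says that the conductances $g''(b-a)$ are nonnegative. The number of particles in an interval is a difference of two heights.

\subsection{Main results}
For a real function $\theta$ on the line, let
\[
 \V(\theta)=\sup_{y_1<\cdots<y_m}\Bigl(|\theta(y_1)|+\sum_{i=1}^{m-1}|\theta(y_{i+1})-\theta(y_i)|+|\theta(y_m)|\Bigr).
\]
On the circle, let $\V(\theta)$ be the total variation of $\theta$ over one turn. We write $N_I$ for the number of particles in $I$, and $\Omega=\C\setminus(-\infty,0]$.

\begin{theorem}[Lee--Yang theorem for convex gases]\label{thm:LY}
Consider a convex gas, and let $f$ be a bounded measurable complex function such that $\V(\Im f)<2\pi$. Then
\[
 \E\Bigl[\exp\sum_if(x_i)\Bigr]\neq0 .
\]
In particular, for every interval or arc $I$, the function $z\mapsto\E[z^{N_I}]$ has no zero in $\Omega$. In the grand-canonical case, all the zeros of $\Xi$ are real and negative.
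\end{theorem}

The last two assertions correspond to $f=(\log z)\one_I$, with $I=\R$ for the second one. The constant $2\pi$ is optimal, as one sees when $\lambda$ is a Dirac mass. The convexity assumption is also optimal.

\begin{proposition}\label{prop:converse}
Let $g:(0,\infty)\to\R$ be nonincreasing. Assume that, for $N=2$, the polynomial $\E[z^{N_I}]$ has only real zeros for every $\beta$, every $\lambda$ and every interval $I$. Then $g$ is convex.
\end{proposition}

We next turn to the thermodynamic limit. Let $\lambda$ be the Lebesgue measure on $\R$ or the counting measure on $\Z$, and let $g\geq0$. Let $\Xi_L(z)$ be the grand partition function for the measure $\one_{[-L,L]}\lambda$. A \emph{Gibbs state} at activity $z>0$ is a point process whose conditional law in each bounded interval, given the exterior points $(y_j)$, is the grand-canonical gas with the measure $ze^{-\beta\sum_jg(|x-y_j|)}\dd\lambda(x)$ on this interval.

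\begin{theorem}[Absence of phase transition]\label{thm:analytic}
Let $\lambda$ be as above, and let $g\geq0$ be a convex repulsion that is integrable at infinity.
\begin{enumerate}
\item For every $\beta,z>0$, there is exactly one Gibbs state. It is the local limit in total variation of the grand-canonical gases on $[-L,L]$.
\item The pressure $p(\beta,z)=\lim_{L\to\infty}(2L)^{-1}\log\Xi_L(z)$ and each value $\rho_k(x_1,\ldots,x_k)$ of the correlation functions of the Gibbs state are real-analytic in $(\beta,z)\in(0,\infty)^2$. For each $\beta>0$, they extend holomorphically to $z\in\Omega$.
\item For every $\beta,z>0$, we have $\int|\rho_2(0,y)-\rho_1(0)\rho_1(y)|\dd\lambda(y)<\infty$.
\end{enumerate}
\end{theorem}

The theorem applies to the antiferromagnetic Ising chain with couplings $r^{-s}$ for every $s>1$, at every temperature and in every magnetic field. For the circular Riesz gas, it has the following consequence.

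\begin{corollary}[Analyticity of the free energy of the Riesz gas]\label{cor:free}
Let $s>1$, and let $Z_N$ be the partition function~\eqref{eq:ZN} of the circular Riesz gas. Then $\lim_{N\to\infty}N^{-1}\log Z_N$ is a real-analytic function of $\beta\in(0,\infty)$.
\end{corollary}

We do not prove the analyticity of the free energy for $0<s\leq1$, where the density is fixed by the neutralizing background and not by the activity. In that range, Theorem~\ref{thm:LY} still describes the fluctuations. We say that an integer-valued random variable $X$, with mean $m$ and variance $\sigma^2>0$, satisfies the \emph{Bernoulli bounds} if, for every $k\in\Z$, $t\geq0$ and $|\vartheta|<\pi$,
\begin{gather}
 \Bigl|\P(X=k)-\frac{e^{-(k-m)^2/(2\sigma^2)}}{\sigma\sqrt{2\pi}}\Bigr|\leq\frac{C_0}{\sigma^2},\label{eq:lclt}\\
 \P(|X-m|\geq t)\leq2\exp\Bigl(-\frac{t^2}{2\sigma^2+2t/3}\Bigr),\label{eq:bernstein}\\
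 e^{-2\sigma^2\tan^2(\vartheta/2)}\leq\bigl|\E[e^{i\vartheta X}]\bigr|\leq e^{-2\sigma^2\sin^2(\vartheta/2)}.\label{eq:char}
\end{gather}
Here and below, $C_0$ is an absolute constant.

\begin{theorem}[Counting statistics]\label{thm:count}
Consider a convex gas, or a point process on $\R$ that is a limit in law of translated and rescaled convex gases. Then, for every bounded interval $I$, there exist $c\geq0$ and a summable sequence $(p_j)$ in $[0,1]$ such that
\begin{equation}\label{eq:product}
 \E[z^{N_I}]=e^{c(z-1)}\prod_{j\geq1}(1-p_j+p_jz).
\end{equation}
Unless it is constant, $N_I$ satisfies the Bernoulli bounds. Moreover, for a canonical convex gas and a real function $\theta$ with $\V(\theta)<\infty$, if $X=\sum_i\theta(x_i)$ has variance $\sigma^2>0$, then
\begin{equation}\label{eq:BE}
 \sup_{t\in\R}\Bigl|\P(X\leq\E X+t\sigma)-\int_{-\infty}^t\frac{e^{-u^2/2}}{\sqrt{2\pi}}\dd u\Bigr|\leq\frac{C_0\V(\theta)}{\sigma}.
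\end{equation}
\end{theorem}

Thus a count, or a linear statistic of bounded variation, is asymptotically Gaussian as soon as its variance diverges. No assumption is made on the temperature, on the external potential or on the position of the interval. Let $\Riesz_{s,\beta}$ be the limit of the circular Riesz gas constructed in~\cite[Theorem~3]{B2}.

\begin{corollary}[Local central limit theorem]\label{cor:lclt}
Let $0<s<1$ and $\beta>0$. Under $\Riesz_{s,\beta}$ and under $\Sine_\beta$, the count $N_{(0,R]}$ satisfies~\eqref{eq:product} and the Bernoulli bounds, and its variance tends to infinity with $R$. Under $\Riesz_{s,\beta}$, with $v=\cot(\pi s/2)/(2\beta\pi s)$,
\[
 \lim_{R\to\infty}\ \sup_{k\in\Z}\Bigl|\sqrt{2\pi vR^s}\;\P(N_{(0,R]}=k)-e^{-(k-R)^2/(2vR^s)}\Bigr|=0 .
\]
\end{corollary}

Under $\Riesz_{s,\beta}$, the bound~\eqref{eq:bernstein} also shows that a deviation of size $R^{s/2+\varepsilon}$ has probability at most $2e^{-cR^{2\varepsilon}}$ for $0<\varepsilon\leq s/2$ and large $R$. For comparison, the rigidity estimate for sums of gaps in~\cite[Lemma~2.2]{B2} has the exponent $\varepsilon/(4(s+2))$ in place of $2\varepsilon$.

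Theorem~\ref{thm:LY} follows from a result in which the dimension plays no role. Let $G$ be a finite connected graph with vertex set $\mathsf V$. Loops and multiple edges are allowed. Each edge $e$ is oriented from $e^-$ to $e^+$ and carries a weight $\omega_e:\Z\to[0,\infty)$ of one of the following types.
\begin{enumerate}
\item[(a)] The weight has finite support, and $\sum_k\omega_e(k)t^k$ has no zero in $\Omega$.
\item[(b)] We have $\omega_e(k)=e^{-c_ek^2}$ for some $c_e>0$.
\item[(c)] We have $\sum_k\omega_e(k)t^k=e^{c_e(t+1/t)}$ for some $c_e>0$.
\end{enumerate}
A \emph{height function} is a map $h:\mathsf V\to\Z$, modulo additive constants. For $w\in\C^{\mathsf V}$ with $\sum_xw_x=0$, let
\[
 \mathcal Z(w)=\sum_he^{w\cdot h}\prod_e\omega_e(h_{e^+}-h_{e^-}).
\]
If $\mathcal Z(0)>0$, then the terms of $\mathcal Z(0)$ define a probability measure on height functions.

\begin{theorem}[Lee--Yang theorem for height functions]\label{thm:graph}
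Assume that $\mathcal Z(0)>0$. Then $\mathcal Z(w)\neq0$ whenever $\sum_x|\Im w_x|<2\pi$. For all vertices $x$ and $y$, the variable $h_x-h_y$ satisfies the Bernoulli bounds, unless it is constant.
\end{theorem}

The three types cover, respectively, random graph homomorphisms to $\Z$, the discrete Gaussian model and the height function dual to the planar XY model. Dirichlet boundary conditions are obtained by merging the boundary vertices. For these models, on any sequence of graphs, a height whose variance diverges satisfies a local central limit theorem.

Finally, Theorem~\ref{thm:graph} also applies to quantum chains. Let $\mathsf c_1,\ldots,\mathsf c_m$ be fermionic annihilation operators and let $\mathsf n_j=\mathsf c_j^*\mathsf c_j$. For $t_j\geq0$, $u_j\in\R$ and a finite convex repulsion $g\geq0$, let
\[
 \mathsf H=-\sum_{j=1}^{m-1}t_j(\mathsf c_j^*\mathsf c_{j+1}+\mathsf c_{j+1}^*\mathsf c_j)+\sum_{i<j}g(j-i)\mathsf n_i\mathsf n_j+\sum_{j=1}^mu_j\mathsf n_j .
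\]

\begin{theorem}[Lee--Yang theorem for quantum chains]\label{thm:quantum}
If $\beta>0$ and $\V(\Im f)<2\pi$, then $\operatorname{Tr}(e^{\sum_jf(j)\mathsf n_j}e^{-\beta\mathsf H})\neq0$.
\end{theorem}

For $g(r)=\Delta(2-r)_+$ with $\Delta\geq0$, this is the open antiferromagnetic XXZ chain in an arbitrary longitudinal field. Its Lee--Yang zeros are therefore real and negative at every temperature.

\subsection{Related results}
\subsubsection{Partition functions with real zeros}
Heilmann and Lieb~\cite{HL} proved that monomer--dimer systems have only real zeros. Chudnovsky and Seymour~\cite{CS} extended their theorem to hard-core gases on claw-free graphs. This covers the grand partition function of hard rods, for which $g$ only takes the values $0$ and $+\infty$, and it is the closest precedent for Theorem~\ref{thm:LY} that we know. Lieb and Sokal~\cite{LS} and Borcea and Br\"and\'en~\cite{BB} developed the theory of operations that preserve a zero-free half-plane, from which Lemma~\ref{lem:GL} is taken. For general repulsive potentials, Michelen and Perkins~\cite{MP} proved the absence of zeros up to an explicit activity.

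\subsubsection{Phase transitions in dimension one}
When the interaction between half-lines is finite, uniqueness and analyticity are due to Ruelle~\cite{R68}, Dobrushin~\cite{Dob} and Cassandro and Olivieri~\cite{CO}; see~\cite{CCO} for unbounded systems. Dyson~\cite{Dy} and Fr\"ohlich and Spencer~\cite{FS82} proved that the ferromagnetic chain has a transition for $1<s\leq2$. For convex repulsions on $\Z$, Hubbard~\cite{Hub} found the ground states and Kerimov~\cite{Ker} obtained uniqueness results for power-law decay. Boursier~\cite{B2} proved the convergence of the circular Riesz gas and the decay of its gap correlations. We are not aware of an earlier proof of analyticity at all temperatures for $1<s\leq2$. The expected phase diagram of the Riesz gas is discussed in~\cite{Lew,Lel}.

\subsubsection{Counting statistics}
For determinantal processes with a Hermitian kernel, \eqref{eq:product} is the factorization of a Fredholm determinant~\cite{HKPV}. Forrester and Lebowitz~\cite{FL} used such formulas to obtain local limit theorems for the ensembles with $\beta\in\{1,2,4\}$. The central limit theorem for the counts is proved in~\cite{KVV} for the $\Sine_\beta$ process of Valk\'o and Vir\'ag~\cite{VV}, and in~\cite{B1,B2} for the Riesz gas. For the passage from zero-free regions to limit theorems, see~\cite{Pit,LPRS,MS,EF}.

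\subsubsection{Height functions}
A correspondence of the form~\eqref{eq:heights} was used by Kjaer and Hilhorst~\cite{KH} for the discrete Gaussian chain. Sheffield~\cite{She} proved that a single height has a log-concave law for all convex gradient potentials. Theorem~\ref{thm:graph} strengthens this conclusion for the weights (a)--(c). On $\Z^2$, the discrete Gaussian model is delocalized at high temperature~\cite{FS81}, and at its critical point~\cite{Lam}. Renormalization identifies the scaling limit of the whole field at sufficiently high temperature~\cite{BPR}. Theorem~\ref{thm:graph} does not identify this limit or the variance, but it applies throughout the delocalized phase.

\subsection{Outline of the proofs}
The main step is to prove that $\E[z^{h_x-h_y}]$ has no zero in $\Omega$. We use induction on the number of edges, simultaneously for all pairs of vertices and all real external fields. We remove an edge $vx$ incident to $x$, and consider on the smaller graph the function
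\[
 F(w_1,w_2)=\E\bigl[e^{w_1(h_x-h_y)+w_2(h_v-h_y)}\bigr].
\]
By induction, $F$ does not vanish when one variable is real and the other has imaginary part in $(-\pi,\pi)$. Zero-free tubes of entire functions are convex, so $F$ does not vanish for $|\Im w_1|+|\Im w_2|<\pi$. The increment $h_x-h_v$ corresponds to the direction $(1,-1)$, which is parallel to a side of this square. For each $z\in\Omega$, the function $t\mapsto\E[z^{h_x-h_y}t^{h_x-h_v}]$ therefore has no zero in a sector of opening $\pi$, that is, in a half-plane. This is what the Gauss--Lucas theorem needs to restore the edge. The choice of an edge incident to $x$ is essential, since it makes $(h_x-h_y)-(h_x-h_v)$ a difference of two heights.

Theorem~\ref{thm:LY} follows from a discrete form of~\eqref{eq:heights}. To prove Theorem~\ref{thm:analytic}, we add an atom of arbitrary mass to $\lambda$. Theorem~\ref{thm:LY} then shows that the density at complex activity omits the negative real axis, so it is bounded uniformly in the volume. Convergence and analyticity at small activity extend to all activities by a continuation argument of Lebowitz and Penrose~\cite{LP}.

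\subsection{Organization of the paper}
\begin{itemize}
\item Section~\ref{sec:prelim} contains three facts of complex analysis and the properties of sums of Bernoulli variables.
\item Section~\ref{sec:graph} proves Theorem~\ref{thm:graph}.
\item Section~\ref{sec:gas} deduces Theorems~\ref{thm:LY} and~\ref{thm:quantum}, and proves Proposition~\ref{prop:converse}.
\item Section~\ref{sec:count} proves Theorem~\ref{thm:count} and Corollary~\ref{cor:lclt}.
\item Section~\ref{sec:thermo} proves Theorem~\ref{thm:analytic} and Corollary~\ref{cor:free}.
\end{itemize}

\subsection{Notation}
\begin{itemize}
\item \emph{Domains.} For $r>0$, we let $\Omega_r=\C\setminus(-\infty,-r]$ and $D_r=\{z\in\C:|z|<r\}$.
\item \emph{Sequences and measures.} We write $\delta_x$ for the Dirac mass at $x$, and also for the indicator sequence of $x$ when $x\in\Z$. Convergence in law of point processes refers to the vague topology.
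\item \emph{Limits.} By Hurwitz's theorem we mean the following statement. On a connected open set, a locally uniform limit of zero-free holomorphic functions is zero-free or identically zero.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}
The results of this section are classical. We prove them in the form in which they are used.

\subsection{Zero-free tubes}
The first lemma is a form of Bochner's tube theorem. The quadratic perturbation in its proof is that of~\cite[Section~2.5]{Hor}.

\begin{lemma}[Convexity of zero-free tubes]\label{lem:tube}
Let $F$ be an entire function on $\C^n$. Then the set
\[
 \Theta(F)=\{\phi\in\R^n:\ F(u+it\phi)\neq0\text{ for every }u\in\R^n\text{ and }0\leq t<1\}
\]
is convex.
\end{lemma}

\begin{proof}
Let $\phi,\phi'\in\Theta(F)$, so that $F$ has no real zero. Suppose that $F(u+it(\alpha\phi+(1-\alpha)\phi'))=0$ for some $u\in\R^n$ and $\alpha,t\in(0,1)$. The set
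\[
 X=\{(w_1,w_2)\in\C^2:F(u+w_1\phi+w_2\phi')=0\}
\]
contains $w^0=(it\alpha,it(1-\alpha))$ and does not contain the origin. It is therefore an analytic set of pure dimension one. Fix $t<t'<1$ and $0<\varepsilon<t'-t$, and let
\[
 T=\{\Im w_1\geq0,\ \Im w_2\geq0,\ \Im(w_1+w_2)\leq t'\},\qquad
 \psi(w)=\Im(w_1+w_2)+\varepsilon\Re(w_1^2+w_2^2).
\]
On $T$, we have $\Re(w_1^2+w_2^2)\geq|\Re w|^2-1$. Hence the set $K$ of minimizers of $\psi$ on $X\cap T$ is nonempty and compact. Since $\phi,\phi'\in\Theta(F)$, the set $X$ does not meet the faces $\Im w_1=0$ and $\Im w_2=0$ of $T$. On the third face, $\psi\geq t'-\varepsilon>t\geq\psi(w^0)$. Thus $K$ lies in the interior of $T$.

The function $\psi$ is the real part of a holomorphic function. By the maximum principle on analytic sets, it is constant on $X$ near each point of $K$. Hence $K$ is open in $X$, and it is a compact analytic subset of $\C^2$ of dimension one. This is impossible, since compact analytic subsets of $\C^2$ are finite.
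\end{proof}

\subsection{Consecutive coefficients}
A zero-free half-plane constrains the ratio of two consecutive coefficients.

\begin{lemma}\label{lem:GL}
Let $\gamma\in\R$, and let $P(t)=\sum_kp_kt^k$ be a Laurent polynomial with no zero in the half-plane $\mathbb H=\{\Re(e^{i\gamma}t)>0\}$. If $p_r\neq0$, then $\Re(e^{-i\gamma}p_{r+1}/p_r)\geq0$.
\end{lemma}

\begin{proof}
Multiplying by a power of $t$, we may assume that $P$ is a polynomial and that $r\geq0$. The complement of $\mathbb H$ is convex. By the Gauss--Lucas theorem, it contains all the zeros $t_j$ of the $r$-th derivative $P^{(r)}$. These zeros are different from $0$, since $P^{(r)}(0)=r!\,p_r$. Therefore $\Re(e^{-i\gamma}/t_j)\leq0$. The lemma follows from the identity
\[
 (r+1)\frac{p_{r+1}}{p_r}=\frac{P^{(r+1)}(0)}{P^{(r)}(0)}=-\sum_j\frac1{t_j}.\qedhere
\]
\end{proof}

\subsection{Continuation in a second parameter}
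The next lemma is the continuation argument of~\cite{LP}.

\begin{lemma}\label{lem:cross}
Let $r>0$, and let $F(\tau,z)$ be holomorphic and bounded by $M_0$ on $D_1\times D_r$. Assume that, for each $\tau\in(-1,1)$, the function $F(\tau,\cdot)$ extends holomorphically to $\Omega_r$, and that on each compact set $K\subset\Omega_r$ it is bounded by a constant $M(K)$ independent of $\tau$. Let $z_0>0$. Then there exist $C,\delta>0$, depending only on $r$, $M_0$, $M$ and $z_0$, and a holomorphic function on $\{|\tau|<\delta,\ |z-z_0|<\delta\}$ that is bounded by $C$ and agrees with $F$ for real $\tau$.
\end{lemma}

\begin{proof}
The map $\Psi(\xi)=4r\xi/(1-\xi)^2$ sends $D_1$ conformally onto $\Omega_r$, and sends $\{|\xi|\leq1/8\}$ into $D_r$. Write $F(\tau,\Psi(\xi))=\sum_nc_n(\tau)\xi^n$, and fix $q$ with $|\Psi^{-1}(z_0)|<q<1$. By Cauchy's formula, $c_n$ is holomorphic on $D_1$, with $|c_n|\leq M_08^n$ on $D_1$ and $|c_n|\leq Cq^{-n}$ on $(-1,1)$. The two-constants theorem in each half of $D_1$ gives
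\[
 |c_n(\tau)|\leq Cq^{-n}8^{n\eta(\tau)},
\]
where $\eta(\tau)$ is the harmonic measure of the half-circle seen from $\tau$. Since $\eta(\tau)\to0$ as $\tau\to0$, the series converges geometrically in a neighborhood of $(0,\Psi^{-1}(z_0))$.
\end{proof}

\subsection{Sums of Bernoulli variables}
A \emph{Bernoulli sum} is a sum of finitely many independent variables with values in $\{0,1\}$. A variable with finitely many values in $\{0,1,2,\ldots\}$ has the law of a Bernoulli sum if and only if its generating polynomial has no zero in $\Omega$, as one sees by factorizing this polynomial.

\begin{lemma}\label{lem:bern}
\begin{enumerate}
\item Let $X$ be a nonconstant limit in law of integer translates of Bernoulli sums, with convergence of the first two moments. Then $X$ satisfies the Bernoulli bounds.
\item Let $X$ be a limit in law of Bernoulli sums $X_n$. Then all the moments converge, and $\E[z^X]$ has the form~\eqref{eq:product}.
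\end{enumerate}
\end{lemma}

\begin{proof}
For the first item, it suffices to treat a Bernoulli sum, with parameters $p_j$. The bound~\eqref{eq:lclt} is then Platonov's local limit theorem, as stated in~\cite{Pit}, and~\eqref{eq:bernstein} is Bernstein's inequality. Moreover, $|\E[e^{i\vartheta X}]|^2=\prod_j(1-q_j)$, where $q_j=4p_j(1-p_j)\sin^2(\vartheta/2)$. Since $1-q_j\geq\cos^2(\vartheta/2)$, the inequalities $q\leq-\log(1-q)\leq q/(1-q)$ give~\eqref{eq:char}.

For the second item, the variance of $X_n$ is at most its mean. Tightness and Chebyshev's inequality thus bound the means by some $m<\infty$. Then $\E[e^{X_n}]\leq e^{(e-1)m}$, so all the moments converge. Order the parameters of $X_n$ as $p_{n,1}\geq p_{n,2}\geq\cdots$. Along a subsequence, $p_{n,j}\to p_j$ for each $j$, and $\sum_jp_{n,j}\to c+\sum_jp_j$ with $c\geq0$. Since $p_{n,j}\leq m/j$, we have $\sum_{j>J}p_{n,j}^2\leq m^2/J$. Expanding the logarithms of the factors with $j>J$, and letting $n\to\infty$ and then $J\to\infty$, proves~\eqref{eq:product}.
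\end{proof}

\section{Zeros for height functions}\label{sec:graph}
We prove Theorem~\ref{thm:graph}. We first treat the weights with at most two nonzero values, and then build the other weights from them.

\subsection{Elementary weights}
We call a weight $\omega:\Z\to[0,\infty)$ \emph{elementary} if it vanishes outside two consecutive integers. This class is preserved by shifts of $k$, by the reflection $k\mapsto-k$ and by multiplication by $e^{uk}$ for $u\in\R$. In particular, we may reverse the orientation of an edge.

If $u\in\R^{\mathsf V}$ has zero sum and the graph is connected, then $u\cdot h$ is a real linear combination of the increments of $h$ along a spanning tree. The factor $e^{u\cdot h}$ can therefore be absorbed into the weights, which remain elementary. We refer to this operation as a \emph{real tilt}.

\begin{proposition}\label{prop:key}
Let $G$ be a finite connected graph with elementary weights, and let $x$ and $y$ be vertices. Then
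\[
 P(w)=\sum_he^{w(h_x-h_y)}\prod_e\omega_e(h_{e^+}-h_{e^-})
\]
is identically zero or has no zero in the strip $|\Im w|<\pi$.
\end{proposition}

\begin{proof}
The sum is finite because $G$ is connected. We argue by induction on the number of edges. The assertion is clear if $x=y$, which covers the graph with no edge. Let $x\neq y$, and choose an edge $e$ from a vertex $v\neq x$ to $x$. Let $G'$ be the graph obtained by deleting $e$, and let $\omega'(h)$ be the product of the weights of its edges. Write $\omega_e=\alpha_0\delta_r+\alpha_1\delta_{r+1}$, with $\alpha_0,\alpha_1\geq0$.

\step{Step 1: the case of a bridge}
Assume that $G'$ is disconnected. A height function on $G$ consists of a height function on the component of $x$, a height function on the component of $v$ and the value of $h_x-h_v$. The sum factorizes accordingly. If $y$ is in the component of $x$, then $P$ is a constant times the function associated with this component and the pair $(x,y)$. Otherwise, $P$ is a constant times $e^{rw}(\alpha_0+\alpha_1e^w)$ times the function associated with the component of $v$ and the pair $(v,y)$. The induction hypothesis concludes in both cases. From now on, $G'$ is connected.

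\step{Step 2: contraction of the edge}
For $k\in\Z$, let
\[
 p_k(w)=\sum_{h:\ h_x-h_v=k}e^{w(h_x-h_y)}\omega'(h),\qquad\text{so that}\qquad P=\alpha_0p_r+\alpha_1p_{r+1}.
\]
Substituting $h_x=h_v+k$ merges $x$ with $v$ in $G'$ and shifts the weights of the edges at $x$. Thus $e^{-kw}p_k(w)$ is the function associated with the pair $(v,y)$ in a connected graph with fewer edges and elementary weights. By induction, $p_k$ is identically zero or has no zero in the strip. This concludes the proof if $\alpha_0p_r$ or $\alpha_1p_{r+1}$ is identically zero. We may therefore assume that $\alpha_0,\alpha_1>0$ and that $p_r$ has no zero in the strip.

\step{Step 3: deletion of the edge}
Consider the entire function
\[
 F(w_1,w_2)=\sum_he^{w_1(h_x-h_y)+w_2(h_v-h_y)}\omega'(h),
\]
which is positive on $\R^2$. If $w_2$ is real, then the factor $e^{w_2(h_v-h_y)}$ is a real tilt of $G'$. The induction hypothesis for the pair $(x,y)$ shows that $F(w_1,w_2)\neq0$ when $|\Im w_1|<\pi$. If $w_1$ is real, then the induction hypothesis for the pair $(v,y)$ shows in the same way that $F(w_1,w_2)\neq0$ when $|\Im w_2|<\pi$. Hence $\Theta(F)$ contains $(\pm\pi,0)$ and $(0,\pm\pi)$. By Lemma~\ref{lem:tube},
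\begin{equation}\label{eq:square}
 F(w_1,w_2)\neq0\qquad\text{if}\qquad|\Im w_1|+|\Im w_2|<\pi .
\end{equation}

\step{Step 4: restoration of the edge}
Fix $w$ with $\vartheta=\Im w\in(-\pi,\pi)$. For $\tau\in\C$, we have
\[
 F(w+\tau,-\tau)=\sum_kp_k(w)e^{k\tau},\qquad
 |\vartheta+\Im\tau|+|\Im\tau|=\max\bigl(|\vartheta|,|\vartheta+2\Im\tau|\bigr).
\]
By~\eqref{eq:square}, the sum does not vanish when $|\Im\tau+\vartheta/2|<\pi/2$. In other words, the Laurent polynomial $\sum_kp_k(w)t^k$ has no zero in the half-plane $\Re(e^{i\vartheta/2}t)>0$. Lemma~\ref{lem:GL} gives
\[
 \Re\Bigl(e^{-i\vartheta/2}\frac{P(w)}{p_r(w)}\Bigr)
 =\alpha_0\cos\frac\vartheta2+\alpha_1\Re\Bigl(e^{-i\vartheta/2}\frac{p_{r+1}(w)}{p_r(w)}\Bigr)
 \geq\alpha_0\cos\frac\vartheta2>0 .
\]
Therefore $P(w)\neq0$.
\end{proof}

\subsection{General weights}
\begin{proof}[Proof of Theorem~\ref{thm:graph}]
\
\step{Step 1: elementary weights}
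We apply Lemma~\ref{lem:tube} to $\mathcal Z$ on the space of vectors with zero sum. By Proposition~\ref{prop:key} and a real tilt, $\Theta(\mathcal Z)$ contains $\pi(\one_{\{x\}}-\one_{\{y\}})$ for all vertices $x$ and $y$. The convex hull of these vectors is $\{\phi:\sum_x\phi_x=0,\ \sum_x|\phi_x|\leq2\pi\}$. This proves that $\mathcal Z(w)\neq0$ for $\sum_x|\Im w_x|<2\pi$. Proposition~\ref{prop:key} also shows that $h_x-h_y$ has the law of an integer translate of a Bernoulli sum.

\step{Step 2: weights of type \textup{(a)}}
For such a weight, $\sum_k\omega_e(k)t^k=ct^r\prod_j(1+a_jt)$ with $c,a_j>0$. Hence $\omega_e$ is a convolution of elementary weights. We replace $e$ by a path whose edges carry these weights, and set $w=0$ at the new vertices. This changes neither $\mathcal Z$ nor the law of the original heights, so the conclusions of Step~1 hold.

\step{Step 3: weights of types \textup{(b)} and \textup{(c)}}
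The weight
\[
 b_n(k)=\binom{2n}{n+k}\Big/\binom{2n}{n}
\]
is of type (a). For $|k|\leq n$, it equals $\prod_{j=1}^{|k|}(1-\frac{2j-1}{n+j})$. Hence $b_n(k)\leq e^{-k^2/(2n)}$ for every $k$, and $n\log b_n(k)\to-k^2$ for fixed $k$. We replace an edge of type (b) by $\lceil c_en\rceil$ parallel edges of weight $b_n$. The product of their weights converges to $e^{-c_ek^2}$ and is at most $e^{-c_ek^2/2}$. We replace a weight of type (c) by the coefficients of $(1+c_et/n)^n(1+c_e/(nt))^n$. They converge to $\omega_e(k)$ and are at most $\omega_e(k)$, since $\binom njn^{-j}\leq1/j!$.

The dominating weights are bounded and have exponential moments of all orders. Parametrizing $h$ by its increments on a spanning tree, we see by dominated convergence that the approximating functions converge locally uniformly to $\mathcal Z$. Since $\mathcal Z(0)>0$, Hurwitz's theorem proves the first assertion. The law and the moments of $h_x-h_y$ also converge, and Lemma~\ref{lem:bern} proves the second.
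\end{proof}

\section{Zeros for convex gases}\label{sec:gas}
We write a gas on finitely many sites as a height function, and then pass to general measures $\lambda$ and to quantum chains.

\subsection{Change of coordinates}
Let $y_1<\cdots<y_m$ and $\lambda=\sum_i\lambda_i\delta_{y_i}$, with $\lambda_i\geq0$. Adding sites of zero mass, we may assume that $m\geq3$. We describe a configuration by its occupation numbers $n_i\in\{0,1\}$.

\begin{lemma}\label{lem:encode}
Consider a convex gas with this measure $\lambda$ and with a finite potential $g$. There is a connected graph, with weights of types \textup{(a)} and \textup{(b)}, whose height functions of positive weight are in bijection with the configurations of positive weight. The two weights are proportional. For every real function $\theta$, there exists a vector $\phi$ with zero sum such that $\sum_a|\phi_a|\leq\V(\theta)$ and $\sum_i\theta(y_i)n_i-\phi\cdot h$ is constant.
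\end{lemma}

\begin{proof}
Let $g_{ij}=g(|y_i-y_j|)$ for $i\neq j$, and let $g_{ii}=D$, where $D$ is a large constant. Since $n_i^2=n_i$, the energy is
\[
 \sum_{i<j}g_{ij}n_in_j=\frac12\sum_{i,j}g_{ij}n_in_j-\frac D2\sum_in_i .
\]

\step{Step 1: the line}
In the canonical case, we add a constant to $g$ so that $g_{ij}\geq0$. Let the vertices be $0,\ldots,m$, and let $n_i=h_i-h_{i-1}$. Set $g_{ij}=0$ if $i$ or $j$ belongs to $\{0,m+1\}$. Summation by parts gives $\sum_{i,j}g_{ij}n_in_j=-\sum_{a,b}c_{ab}h_ah_b$, where
\begin{equation}\label{eq:cab}
 c_{ab}=g_{a+1,b}+g_{a,b+1}-g_{ab}-g_{a+1,b+1}.
\end{equation}
This matrix is symmetric and its rows have zero sum. Hence
\begin{equation}\label{eq:dirichlet}
 \sum_{i,j}g_{ij}n_in_j=\sum_{a<b}c_{ab}(h_a-h_b)^2 .
\end{equation}

We check that $c_{ab}\geq0$ for $a<b$. If $b=a+1$, then the first term of~\eqref{eq:cab} is $D$ and the others do not involve $D$, so it suffices to take $D$ large. Let $b\geq a+2$. If $a\geq1$ and $b<m$, then the distances $y_b-y_a$ and $y_{b+1}-y_{a+1}$ lie between $y_b-y_{a+1}$ and $y_{b+1}-y_a$, and the two pairs have the same sum. Convexity gives $c_{ab}\geq0$. The remaining coefficients are
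\[
 c_{0b}=g_{1b}-g_{1,b+1}\quad(b<m),\qquad c_{am}=g_{a+1,m}-g_{am}\quad(a\geq1),\qquad c_{0m}=g_{1m}.
\]
They are nonnegative, since $g$ is nonincreasing and $g_{1m}\geq0$.

We join $a$ to $b$ by an edge of weight $e^{-\beta c_{ab}k^2/2}$ whenever $a<b$ and $c_{ab}>0$. We also join $i-1$ to $i$ by an edge of weight $\delta_0+\lambda_ie^{\beta D/2}\delta_1$. In the canonical case, we add an edge of weight $\delta_N$ from $0$ to $m$. This graph has the required weights. For the last assertion, let $\theta_i=\theta(y_i)$ and $\theta_0=\theta_{m+1}=0$, and take $\phi_a=\theta_a-\theta_{a+1}$.

\step{Step 2: the circle}
We take the indices modulo $m$, and let $n_i=h_i-h_{i-1}+N\one_{i=1}$. This is a bijection between height functions on $\Z/m\Z$ and integer vectors of sum $N$. With cyclic indices in~\eqref{eq:cab}, the identity~\eqref{eq:dirichlet} holds up to an affine function of $(n_i)$, which we absorb into the masses $\lambda_i$. If $a$ and $b$ are adjacent, then $c_{ab}\geq0$ for large $D$. Otherwise, the four sites have lifts $y_a<y_{a+1}<y_b<y_{b+1}<y_a+1$. The symmetry of $g$ allows us to compute~\eqref{eq:cab} with these lifts, and convexity on $(0,1)$ gives $c_{ab}\geq0$. The edge from $i-1$ to $i$ carries the elementary weight that imposes $n_i\in\{0,1\}$ and includes the mass of the site. We take again $\phi_a=\theta_a-\theta_{a+1}$.
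\end{proof}

\subsection{Classical gases}
\begin{proof}[Proof of Theorem~\ref{thm:LY}]
Replacing $\lambda$ by $e^{\Re f}\lambda$, we may assume that $f=i\theta$ with $\theta$ real. It suffices to show that the entire function
\[
 \Phi(w)=\E\Bigl[\exp\Bigl(w\sum_i\theta(x_i)\Bigr)\Bigr]
\]
has no zero in the strip $\V(\theta)|\Im w|<2\pi$. Since $\Phi(0)=1$, Hurwitz's theorem shows that this property is preserved by locally uniform limits.

\step{Step 1: finitely many sites}
If $\lambda$ has finite support and $g$ is finite, then the property follows from Lemma~\ref{lem:encode} and Theorem~\ref{thm:graph}. Suppose that $g$ takes the value $+\infty$. We interpolate $g$ linearly between those distances $y_j-y_i$ at which it is finite. We extend the result by a constant on the right and with slope $-k$ on the left. If there is no such distance, we take the constant $k$. For large $k$, this defines a finite convex repulsion, which is nonnegative if $g$ is, and which converges to $g$ at each distance $y_j-y_i$. We let $k\to\infty$.

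\step{Step 2: finite measures}
Let $\lambda$ have finite mass $|\lambda|>0$, let $Y_1,Y_2,\ldots$ be independent with law $\lambda/|\lambda|$, and let $\lambda^{(m)}=\frac{|\lambda|}m\sum_{k\leq m}\delta_{Y_k}$. Let $Z_N^{(m)}(w)$ be the integral~\eqref{eq:ZN} for the complex measure $e^{w\theta}\lambda^{(m)}$. The integrand vanishes when two points coincide. Up to a factor that tends to $1$, $Z_N^{(m)}(w)$ is therefore a $U$-statistic with an integrable kernel. By the strong law of large numbers for $U$-statistics, it converges almost surely to the integral~\eqref{eq:ZN} for $e^{w\theta}\lambda$.

We fix a realization for which this convergence holds for all rational $w$ and all the relevant values of $N$. Since $|Z_N^{(m)}(w)|\leq e^{N|w|\sup|\theta|}Z_N^{(m)}(0)$, Vitali's theorem shows that the convergence is locally uniform in $w$. This settles the canonical case. In the grand-canonical case, the bound $Z_N^{(m)}(0)\leq|\lambda|^N/N!$ allows us to sum over $N$.

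\step{Step 3: $\sigma$-finite measures}
In the canonical case, we restrict $\lambda$ to an increasing sequence of sets of finite measure that exhausts the space, and use dominated convergence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:converse}]
Let $0<a<b$, let $\lambda=\delta_{-b}+\delta_{-a}+\delta_a+\delta_b$ and let $I=[-a,a]$. Then $\E[z^{N_I}]$ is proportional to
\[
 e^{-\beta g(2b)}+2\bigl(e^{-\beta g(b-a)}+e^{-\beta g(a+b)}\bigr)z+e^{-\beta g(2a)}z^2 .
\]
The discriminant is nonnegative and $g(b-a)\geq g(a+b)$, so $4e^{-2\beta g(a+b)}\geq e^{-\beta(g(2a)+g(2b))}$. Letting $\beta\to\infty$ gives $2g(a+b)\leq g(2a)+g(2b)$. A monotone midpoint-convex function is convex.
\end{proof}

\subsection{Quantum chains}
\begin{proof}[Proof of Theorem~\ref{thm:quantum}]
We index the occupation basis by the heights $h_a=n_1+\cdots+n_a$, for $0\leq a\leq m$. Write $\mathsf H=\mathsf K+\mathsf W$, where $\mathsf K$ is the hopping term and $\mathsf W$ is diagonal. A hop between neighboring sites of an open chain produces no fermionic sign. Thus $\mathsf K(h,h')=-t_a$ if $h$ and $h'$ differ by $\pm1$ at a single index $1\leq a<m$, and the other entries vanish. Let $t_0=t_m=0$ and $\varepsilon=\beta/M$, and let
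\[
 \mathsf T(h,h')=\prod_{a=0}^m\omega_a(h_a-h_a'),\qquad\omega_a=\delta_0+\varepsilon t_a(\delta_1+\delta_{-1}).
\]
Then $\mathsf T=\mathrm{Id}-\varepsilon\mathsf K+O(\varepsilon^2)$, so $(\mathsf Te^{-\varepsilon\mathsf W})^M\to e^{-\beta\mathsf H}$ as $M\to\infty$. For large $M$, we have $\varepsilon t_a\leq1/2$, and $\omega_a$ is of type (a).

We take $M$ copies of the graph of Lemma~\ref{lem:encode} for the classical weight $e^{-\varepsilon\mathsf W}$. For each $a$, we join the $M$ copies of the vertex $a$ in a cycle, by edges of weight $\omega_a$. Expanding the trace shows that $\operatorname{Tr}(e^{\sum_jf(j)\mathsf n_j}(\mathsf Te^{-\varepsilon\mathsf W})^M)$ is a positive multiple of $\mathcal Z(w)$ for this graph. Here $w_a=f(a)-f(a+1)$ on the first copy, with $f(0)$ and $f(m+1)$ replaced by $0$, and $w=0$ on the other copies. By Theorem~\ref{thm:graph}, the trace has no zero on the convex open set of vectors $(f(j))_{1\leq j\leq m}$ such that $\sum_a|\Im w_a|<2\pi$. Hurwitz's theorem concludes the proof.
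\end{proof}

\section{Counting statistics}\label{sec:count}
We use the following theorem of Eremenko and Fryntov~\cite{EF}, which extends a result of Michelen and Sahasrabudhe~\cite{MS}. Let $X$ be a bounded random variable with variance $\sigma^2>0$, and assume that $\E[e^{wX}]\neq0$ for $|\Im w|<\delta$. Then the distribution function of $(X-\E X)/\sigma$ is within $C/(\sigma\delta)$ of the standard Gaussian one, for an absolute constant $C$.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The bound~\eqref{eq:BE} follows from this result and from Theorem~\ref{thm:LY}, with $\delta=2\pi/\V(\theta)$.

Let $\mathcal B$ be the closure of the set of laws of Bernoulli sums for weak convergence. By Lemma~\ref{lem:bern}, it remains to show that the law of $N_I$ belongs to $\mathcal B$. If the gas is canonical or if $\lambda$ has finite support, then $N_I$ is bounded, and Theorem~\ref{thm:LY} shows that it has the law of a Bernoulli sum. For a general grand-canonical gas, we use the approximation of Step~2 of the proof of Theorem~\ref{thm:LY}, with $\theta=\one_I$.

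For a limiting process, at most countably many points are occupied with positive probability. If the endpoints of $I$ avoid these points, then $N_I$ is a limit in law of counts of convex gases, so its law is in $\mathcal B$. The indicator of any bounded interval is a pointwise limit of indicators of such intervals, contained in a fixed compact set. The corresponding counts converge almost surely.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lclt}]
Theorem~\ref{thm:count} applies to $\Riesz_{s,\beta}$ by~\cite[Theorem~3]{B2}, and to $\Sine_\beta$ because it is the bulk limit of the Gaussian $\beta$-ensemble~\cite{VV}. Under $\Riesz_{s,\beta}$, the count $N_{(0,R]}$ has mean $R$ and variance $vR^s+o(R^s)$, by~\cite[Corollary~1.1]{B2}. Inserting these values into~\eqref{eq:lclt} gives the stated limit. Under $\Sine_\beta$, the centered count divided by $\sqrt{\log R}$ has a nondegenerate Gaussian limit~\cite{KVV}. Its variance therefore diverges, by Fatou's lemma.
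\end{proof}

\section{Uniqueness and analyticity}\label{sec:thermo}
In this section, $g$ and $\lambda$ satisfy the assumptions of Theorem~\ref{thm:analytic}. We set $g(0)=+\infty$ and $g(-x)=g(x)$, and we let $e^{-\beta g}=0$ where $g=+\infty$. For $\Re\beta>0$ and a measurable function $a$ with bounded support and $|a|\leq1$, let
\[
 \Xi(z,a)=\sum_{N\geq0}\frac{z^N}{N!}\int e^{-\beta\sum_{i<j}g(x_i-x_j)}\prod_{i=1}^Na(x_i)\dd\lambda(x_i).
\]
Inserting a particle at $x$ replaces $a$ by $a^x=ae^{-\beta g(\cdot-x)}$. We study the ratio
\[
 R_x(z,a)=z\,\frac{\Xi(z,a^x)}{\Xi(z,a)} .
\]
For $\beta,z>0$ and $0\leq a\leq1$, we have $0<R_x(z,a)\leq z$. The correlation functions of the grand-canonical gas with the measure $za\lambda$ are then
\begin{equation}\label{eq:corr}
 \rho_k^a(x_1,\ldots,x_k)=e^{-\beta\sum_{i<j}g(x_i-x_j)}\prod_{i=1}^ka(x_i)\,R_{x_i}\Bigl(z,a\prod_{j<i}e^{-\beta g(\cdot-x_j)}\Bigr)\leq z^k .
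\end{equation}

\subsection{A bound at complex activity}
The next lemma converts the absence of zeros into a bound that does not depend on the volume.

\begin{lemma}\label{lem:normal}
For every compact set $K\subset\Omega$, there exists $C(K)$ such that $|R_x(z,a)|\leq C(K)$ for all $z\in K$, $x\in\R$, $\beta>0$ and $0\leq a\leq1$ with bounded support.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:LY}, $R_x(\cdot,a)$ is holomorphic and has no zero on $\Omega$. For $t>0$, the grand partition function for the measure $a\lambda+t\delta_x$ is $\Xi(z,a)+tz\,\Xi(z,a^x)$. Theorem~\ref{thm:LY} applied to this measure gives $R_x(z,a)\neq-1/t$. Hence $R_x(\cdot,a)$ maps $\Omega$ into $\Omega$. Its principal square root has positive real part, and its value at $z=1$ belongs to $(0,1]$. By Carath\'eodory's inequality, after a conformal map of $\Omega$ onto the disc, such functions are uniformly bounded on $K$.
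\end{proof}

\subsection{Small activity}
Fix $\beta_0>0$. For $|\beta-\beta_0|<\beta_0$, we have $|e^{-\beta g}|\leq1$ and $|1-e^{-\beta g}|\leq\kappa$, where $\kappa=\min(2,2\beta_0g)$ is $\lambda$-integrable. Fix $r>0$ such that $4r\int\kappa\,\dd\lambda\leq1$. The following estimates are standard. We derive them from a recursion of the kind used in~\cite{MP}. Convolutions are taken with respect to $\lambda$, and $x$ belongs to the support of $\lambda$.

\begin{lemma}\label{lem:small}
There exists a $\lambda$-integrable function $\mathcal K\geq0$ with the following property. Let $|\beta-\beta_0|<\beta_0$ and $|z|\leq r$, and let $a$ and $a'$ have bounded support and modulus at most $1$. Then $\Xi(z,a)\neq0$, $|R_x(z,a)|\leq2|z|$ and
\begin{equation}\label{eq:lip}
 |R_x(z,a)-R_x(z,a')|\leq(\mathcal K*|a-a'|)(x).
\end{equation}
\end{lemma}

\begin{proof}
Along a segment $a_t$ on which $\Xi$ does not vanish, termwise differentiation gives
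\begin{equation}\label{eq:logder}
 \frac{\dd}{\dd t}\log\Xi(z,a_t)=\int\partial_ta_t(y)\,R_y(z,a_t)\dd\lambda(y).
\end{equation}
For $a_t=(1-t)a+ta^x$, this yields
\begin{equation}\label{eq:rec}
 \frac{\Xi(z,a^x)}{\Xi(z,a)}=\exp\Bigl(-\int_0^1\!\!\int(1-e^{-\beta g(y-x)})\,a(y)R_y(z,a_t)\dd\lambda(y)\dd t\Bigr).
\end{equation}

\step{Step 1: the uniform bound}
Fix a bounded interval $\Lambda$. Say that a radius $\varrho$ is good if $\Xi(z,a)\neq0$ and $|\Xi(z,a^x)/\Xi(z,a)|\leq2$ for all $|z|\leq\varrho$, all $x$ and all $|a|\leq\one_\Lambda$. The radius $0$ is good. Let $\varrho\leq r$ be good, and let $|z|\leq\varrho$. The exponent in~\eqref{eq:rec} has modulus at most $1/2$, so the ratio has modulus at most $e^{1/2}<2$. By~\eqref{eq:logder} with $a_t=ta$, we also have $|\Xi(z,a)|\geq e^{-2r\lambda(\Lambda)}$. The functions $\Xi(\cdot,a)$ are bounded by $e^{|z|\lambda(\Lambda)}$, hence equicontinuous on bounded sets. Therefore $\varrho+\eta$ is good for some $\eta>0$ independent of $\varrho$. After finitely many steps, $r$ is good.

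\step{Step 2: comparison of two fields}
Let $k=2r\kappa$, so that $\int k\,\dd\lambda\leq1/2$. Let $d$ be a function with $|a-a'|\leq d\leq2$. Then $|a_t-a_t'|\leq d$, and~\eqref{eq:rec} gives
\[
 |R_x(z,a)-R_x(z,a')|\leq\int_0^1\!\!\int k(y-x)\bigl(2rd(y)+|R_y(z,a_t)-R_y(z,a_t')|\bigr)\dd\lambda(y)\dd t .
\]
Starting from the bound $4r$ and iterating $n$ times, we bound the left-hand side by
\[
 2r\sum_{j=1}^n(k^{*j}*d)(x)+4r2^{-n}.
\]
This proves~\eqref{eq:lip}, with $\mathcal K=2r\sum_{j\geq1}k^{*j}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:analytic}}
\begin{proof}
\
\step{Step 1: convergence of the ratios}
Let $a_n$ have bounded support and modulus at most $1$, and assume that $a_n\to a$ almost everywhere for $\lambda$. By~\eqref{eq:lip} and dominated convergence, $R_x(\cdot,a_n)$ converges on $D_r$ to a limit that depends only on $a$. We denote it by $R_x(\cdot,a)$.

Assume in addition that $\beta$ is real and that $0\leq a_n\leq1$. Lemmas~\ref{lem:normal} and~\ref{lem:small} bound these functions uniformly on each compact subset of $\Omega_r=\Omega\cup D_r$. By Vitali's theorem, the convergence holds locally uniformly on $\Omega_r$. In particular, if $a_n\to1$ almost everywhere, then for every $z>0$ the functions~\eqref{eq:corr} converge almost everywhere to
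\begin{equation}\label{eq:corrlim}
 \rho_k(x_1,\ldots,x_k)=e^{-\beta\sum_{i<j}g(x_i-x_j)}\prod_{i=1}^kR_{x_i}\Bigl(z,\prod_{j<i}e^{-\beta g(\cdot-x_j)}\Bigr).
\end{equation}

\step{Step 2: uniqueness}
The existence of a Gibbs state is classical; see~\cite{R70} for the continuum and~\cite{Geo} for the lattice. Consider any Gibbs state. Given its points $(y_j)$ outside $[-n,n]$, its correlation functions in this interval are~\eqref{eq:corr}, with
\[
 a_n(x)=\one_{[-n,n]}(x)\exp\Bigl(-\beta\sum_{|y_j|>n}g(x-y_j)\Bigr).
\]
By~\eqref{eq:corr}, the intensity of the state is at most $z$. For fixed $x$, the sum in the exponential decreases with $n$, and its expectation tends to zero because $g$ is integrable at infinity. By Fubini's theorem, almost surely, $a_n\to1$ almost everywhere. Step~1 and dominated convergence show that the correlation functions of the state are given by~\eqref{eq:corrlim}.

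The density of the event that a bounded interval $\Lambda$ contains exactly the points $x_1,\ldots,x_k$ is
\[
 \sum_{j\geq0}\frac{(-1)^j}{j!}\int_{\Lambda^j}\rho_{k+j}(x_1,\ldots,x_k,y)\dd\lambda^{\otimes j}(y).
\]
The bound $\rho_k\leq z^k$ makes this series absolutely convergent, so the Gibbs state is unique. With $a_n=\one_{[-n,n]}$, the same formula and dominated convergence give the convergence in total variation on $\Lambda$.

\step{Step 3: the pressure}
Let $\rho(\beta,z)=R_0(z,1)$. By translation invariance, for $z\in\Omega_r$,
\[
 \frac{z}{2L}\partial_z\log\Xi_L(z)=\frac1{2L}\int_{[-L,L]}R_0(z,\one_{[-L-x,L-x]})\dd\lambda(x).
\]
By Step~1, the integrand is bounded and tends to $\rho(\beta,z)$ as $L-|x|\to\infty$, locally uniformly in $z$. The right-hand side therefore converges to $\rho(\beta,z)$. Since $|R_0|\leq2|z|$ on $D_r$, we obtain
\begin{equation}\label{eq:pressure}
 p(\beta,z)=\int_0^z\rho(\beta,z')\frac{\dd z'}{z'} .
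\end{equation}
In particular, $p(\beta,\cdot)$ and the functions~\eqref{eq:corrlim} are holomorphic on $\Omega_r$.

\step{Step 4: joint analyticity}
Let $\beta=\beta_0(1+\tau)$. Each ratio in~\eqref{eq:corrlim} is, on $D_1\times D_r$, a pointwise limit of holomorphic functions of $(\tau,z)$ bounded by $2r$. It is thus holomorphic and bounded there. For real $\tau$, it extends to $\Omega_r$, with bounds on compact sets that do not depend on $\tau$. By~\eqref{eq:pressure}, the pressure has the same properties. Lemma~\ref{lem:cross} shows that all these functions are analytic near $(\beta_0,z_0)$ for every $z_0>0$. Since $\beta_0$ is arbitrary, this proves the second item.

\step{Step 5: integrability of the correlations}
Let $\beta=\beta_0$, $z_0>0$ and $a=\one_{[-L,L]}$, and let $\theta$ be a real measurable function with $|\theta|\leq1$. The function $F(\tau,z)=R_0(z,ae^{\tau\theta-1})$ satisfies the assumptions of Lemma~\ref{lem:cross}, with constants independent of $L$ and $\theta$. By Cauchy's estimate, $|\partial_\tau F(0,ez_0)|\leq C$. On the other hand, termwise differentiation gives
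\[
 \partial_\tau F(0,ez_0)=e\int\theta(y)\bigl(\rho_2^a(0,y)-\rho_1^a(0)\rho_1^a(y)\bigr)\dd\lambda(y),
\]
where the correlation functions are taken at activity $z_0$. We choose for $\theta$ the sign of the expression in parentheses, and let $L\to\infty$. Fatou's lemma proves the third item.
\end{proof}

\subsection{The free energy of the circular Riesz gas}
\begin{proof}[Proof of Corollary~\ref{cor:free}]
Let $g(r)=2r^{-s}$, and let $Z_{N,L}$ be the partition function~\eqref{eq:ZN} for the Lebesgue measure on $[0,L]$. This potential is stable and tempered. By~\cite[Chapter~3]{R69}, when $L\to\infty$ and $N/L\to\varrho>0$, the quantity $L^{-1}\log Z_{N,L}$ converges to
\[
 S(\beta,\varrho)=\inf_{z>0}\bigl(p(\beta,z)-\varrho\log z\bigr).
\]
Confining each particle to the middle half of its own cell of length $L/N$ shows that $S(\beta,\varrho)$ is finite for every $\varrho>0$. It is concave, hence continuous, in $\varrho$.

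After dilation by $N$, the pair potential of the circular gas is $2\sum_{k\in\Z}|x+kN|^{-s}$. It is at least $g(|x|)$, and at most $g(|x|)+C(\varepsilon)N^{-s}$ for $|x|\leq(1-\varepsilon)N$. Hence
\[
 e^{-\beta C(\varepsilon)N^{2-s}}Z_{N,(1-\varepsilon)N}\leq Z_N\leq Z_{N,N}.
\]
Since $s>1$, letting $N\to\infty$ and then $\varepsilon\to0$ gives $N^{-1}\log Z_N\to S(\beta,1)$.

By~\eqref{eq:product}, the function $z\partial_z\log\Xi_L(z)=cz+\sum_jp_jz/(1-p_j+p_jz)$ is concave and nondecreasing on $(0,\infty)$. The same holds for $\rho(\beta,\cdot)=z\partial_zp(\beta,\cdot)$. This function tends to $0$ at $z=0$, and it is unbounded because $S(\beta,\varrho)$ is finite for every $\varrho$. Consequently, $\partial_z\rho>0$ on $(0,\infty)$. By Theorem~\ref{thm:analytic} and the implicit function theorem, the solution $z(\beta)$ of $\rho(\beta,z)=1$ is analytic in $\beta$. Hence so is $S(\beta,1)=p(\beta,z(\beta))-\log z(\beta)$.
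\end{proof}

\begin{thebibliography}{HKPV06}
\small
\bibitem[BB09]{BB} J.~Borcea and P.~Br\"and\'en. The Lee--Yang and P\'olya--Schur programs. I. Linear operators preserving stability. \emph{Invent. Math.} 177, 2009.
\bibitem[Bou21]{B1} J.~Boursier. Optimal local laws and CLT for the circular Riesz gas. arXiv:2112.05881.
\bibitem[Bou22]{B2} J.~Boursier. Decay of correlations and thermodynamic limit for the circular Riesz gas. arXiv:2209.00396.
\bibitem[BPR24]{BPR} R.~Bauerschmidt, J.~Park and P.-F.~Rodriguez. The Discrete Gaussian model, I and II. \emph{Ann. Probab.} 52, 2024.
\bibitem[CCO83]{CCO} M.~Campanino, D.~Capocaccia and E.~Olivieri. Analyticity for one-dimensional systems with long range superstable interactions. \emph{J. Stat. Phys.} 33, 1983.
\bibitem[CO81]{CO} M.~Cassandro and E.~Olivieri. Renormalization group and analyticity in one dimension: a proof of Dobrushin's theorem. \emph{Comm. Math. Phys.} 80, 1981.
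\bibitem[CS07]{CS} M.~Chudnovsky and P.~Seymour. The roots of the independence polynomial of a clawfree graph. \emph{J. Combin. Theory Ser. B} 97, 2007.
\bibitem[Dob73]{Dob} R.~L.~Dobrushin. Analyticity of correlation functions in one-dimensional classical systems with slowly decreasing potentials. \emph{Comm. Math. Phys.} 32, 1973.
\bibitem[Dys69]{Dy} F.~J.~Dyson. Existence of a phase-transition in a one-dimensional Ising ferromagnet. \emph{Comm. Math. Phys.} 12, 1969.
\bibitem[EF21]{EF} A.~Eremenko and A.~Fryntov. Stability in the Marcinkiewicz theorem. \emph{J. Math. Phys. Anal. Geom.} 17, 2021.
\bibitem[FL14]{FL} P.~J.~Forrester and J.~L.~Lebowitz. Local central limit theorem for determinantal point processes. \emph{J. Stat. Phys.} 157, 2014.
\bibitem[FS81]{FS81} J.~Fr\"ohlich and T.~Spencer. The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. \emph{Comm. Math. Phys.} 81, 1981.
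\bibitem[FS82]{FS82} J.~Fr\"ohlich and T.~Spencer. The phase transition in the one-dimensional Ising model with $1/r^2$ interaction energy. \emph{Comm. Math. Phys.} 84, 1982.
\bibitem[Geo11]{Geo} H.-O.~Georgii. \emph{Gibbs Measures and Phase Transitions}. De Gruyter, second edition, 2011.
\bibitem[HKPV06]{HKPV} J.~B.~Hough, M.~Krishnapur, Y.~Peres and B.~Vir\'ag. Determinantal processes and independence. \emph{Probab. Surv.} 3, 2006.
\bibitem[HL72]{HL} O.~J.~Heilmann and E.~H.~Lieb. Theory of monomer-dimer systems. \emph{Comm. Math. Phys.} 25, 1972.
\bibitem[H\"or90]{Hor} L.~H\"ormander. \emph{An Introduction to Complex Analysis in Several Variables}. North-Holland, third edition, 1990.
\bibitem[Hub78]{Hub} J.~Hubbard. Generalized Wigner lattices in one dimension and some applications to tetracyanoquinodimethane (TCNQ) salts. \emph{Phys. Rev. B} 17, 1978.
\bibitem[Ker93]{Ker} A.~Kerimov. Absence of phase transitions in one-dimensional antiferromagnetic models with long-range interactions. \emph{J. Stat. Phys.} 72, 1993.
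\bibitem[KH82]{KH} K.~H.~Kjaer and H.~J.~Hilhorst. The discrete Gaussian chain with $1/r^n$ interactions: exact results. \emph{J. Stat. Phys.} 28, 1982.
\bibitem[KVV12]{KVV} E.~Kritchevski, B.~Valk\'o and B.~Vir\'ag. The scaling limit of the critical one-dimensional random Schr\"odinger operator. \emph{Comm. Math. Phys.} 314, 2012.
\bibitem[Lam22]{Lam} P.~Lammers. A dichotomy theory for height functions of the BKT transition. arXiv:2211.14365.
\bibitem[Lel23]{Lel} R.~Lelotte. Phase transitions in one-dimensional Riesz gases with long-range interaction. arXiv:2309.08951.
\bibitem[Lew22]{Lew} M.~Lewin. Coulomb and Riesz gases: the known and the unknown. \emph{J. Math. Phys.} 63, 2022.
\bibitem[LP68]{LP} J.~L.~Lebowitz and O.~Penrose. Analytic and clustering properties of thermodynamic functions and distribution functions for classical lattice and continuum systems. \emph{Comm. Math. Phys.} 11, 1968.
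\bibitem[LPRS16]{LPRS} J.~L.~Lebowitz, B.~Pittel, D.~Ruelle and E.~R.~Speer. Central limit theorems, Lee--Yang zeros, and graph-counting polynomials. \emph{J. Combin. Theory Ser. A} 141, 2016.
\bibitem[LS81]{LS} E.~H.~Lieb and A.~D.~Sokal. A general Lee--Yang theorem for one-component and multicomponent ferromagnets. \emph{Comm. Math. Phys.} 80, 1981.
\bibitem[MP23]{MP} M.~Michelen and W.~Perkins. Analyticity for classical gasses via recursion. \emph{Comm. Math. Phys.} 399, 2023.
\bibitem[MS19]{MS} M.~Michelen and J.~Sahasrabudhe. Central limit theorems and the geometry of polynomials. arXiv:1908.09020.
\bibitem[Pit97]{Pit} J.~Pitman. Probabilistic bounds on the coefficients of polynomials with only real zeros. \emph{J. Combin. Theory Ser. A} 77, 1997.
\bibitem[Rue68]{R68} D.~Ruelle. Statistical mechanics of a one-dimensional lattice gas. \emph{Comm. Math. Phys.} 9, 1968.
\bibitem[Rue69]{R69} D.~Ruelle. \emph{Statistical Mechanics: Rigorous Results}. Benjamin, 1969.
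\bibitem[Rue70]{R70} D.~Ruelle. Superstable interactions in classical statistical mechanics. \emph{Comm. Math. Phys.} 18, 1970.
\bibitem[She05]{She} S.~Sheffield. Random surfaces. \emph{Ast\'erisque} 304, 2005.
\bibitem[VV09]{VV} B.~Valk\'o and B.~Vir\'ag. Continuum limits of random matrices and the Brownian carousel. \emph{Invent. Math.} 177, 2009.
\bibitem[YL52]{LY} C.~N.~Yang and T.~D.~Lee. Statistical theory of equations of state and phase transitions, I and II. \emph{Phys. Rev.} 87, 1952.
\end{thebibliography}

\end{document}
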